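\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{OP}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\S}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\z}{\mathfrak z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
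\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\title[Metric perturbations of the Heisenberg model]{Metric perturbations of the $2d$ classical Heisenberg model: curvature selects the phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Polyakov's prediction says that the classical Heisenberg model on $\Z^2$ is massive at every temperature. Garban and de Montgolfier asked what happens for the Gibbs weight
\[
\exp\Big(-\frac\beta2\sum_{x\sim y}d_g(\sigma_x,\sigma_y)^2\Big)
\]
when $g$ is a rotation-invariant perturbation of the round metric on $\S^2$. The Ricci flow suggests that the model stays massive.

We prove that it does not, in infinite volume limits with periodic boundary conditions. If neither pole minimises the curvature, there is a BKT phase at low temperature. If $g$ is symmetric about the equator and is not exactly round, there is always a BKT phase or an Ising phase.

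The proof has two parts.
\begin{enumerate}
\item For every closed Riemannian target, thermal fluctuations create the potential $\Scal/(48\beta)$, which confines the spins near the minima of the scalar curvature.
\item We obtain power-law decay without Ginibre's inequality and without a dual height function. Neutral defects are integrated out scale by scale in a way that preserves convexity, and a Gaussian bound on the spin current shows that charged defects are rare.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context.}

Polyakov \cite{Pol} predicted that the $\S^2$-valued Heisenberg model on $\Z^2$ has exponential decay of correlations at all positive temperatures. Several proofs have recently been posted \cite{OAI,DHY,Li}, and at a fixed temperature the decay survives a small enough anisotropy \cite{Pei}. (We use none of these results.) The picture changes if the anisotropy is fixed first and the temperature is then lowered. An easy axis produces an Ising phase \cite{Mal,FL}. Garban and de Montgolfier \cite{GM} proved that an easy plane produces a Berezinskii--Kosterlitz--Thouless (BKT) phase.

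These perturbations make some constant configurations cheaper than others, and the proofs start from this fact. A perturbation of the \emph{metric} of the sphere has no such effect.

\begin{definition}[Lattice sigma model]\label{d.model}
Let $(M,g)$ be a smooth closed connected Riemannian manifold. For $N$ a power of $2$, let $\T=\T_N$ be the quotient of $\Z^2$ by the translations $(N,N)$ and $(N,-N)$. On $M^{\T}$, set
\[
\mu_N(d\sigma)=\frac1{Z}\exp\Big(-\frac\beta2\sum_{x\sim y}d_g(\sigma_x,\sigma_y)^2\Big)\prod_{x}\mathrm{vol}_g(d\sigma_x).
\]
A \emph{periodic state} $\mu$ is any subsequential limit of $\mu_N$ as $N\to\infty$.
\end{definition}

Periodic states are translation-invariant Gibbs measures on $\Z^2$, and they are invariant under the isometries of $M$. Every constant configuration has energy zero. In Friedan's perturbative analysis \cite{Fri}, the metric is renormalised by the Ricci flow, which makes any metric on $\S^2$ round. This led Garban and de Montgolfier to suggest that, for an $SO(2)$-invariant perturbation of the round metric, correlations may decay exponentially at large $\beta$. They single this out as the main question left open by their work \cite[Open Problem 1]{GM}. We answer it here.

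\subsection{Main results.}

We call \emph{metric of revolution} a smooth metric on $\S^2$ that is invariant under rotations about the vertical axis and reflections in vertical planes. Geodesic polar coordinates at a pole show that every smooth $SO(2)$-invariant metric is isometric to such a metric. We call it \emph{even} if it is also invariant under the reflection in the equator. We write $\sigma^{1,2}=(\sigma^1,\sigma^2)$.

We say that $\mu$ is in a \emph{BKT phase} if there are $c,C,\alpha_1,\alpha_2>0$ such that
\begin{equation}\label{e.BKT}
\frac{c}{|x|^{\alpha_1}}\le\mu\big(\sigma_0^{1,2}\cdot\sigma_x^{1,2}\big)\le\frac{C}{|x|^{\alpha_2}}\qquad\text{for all }x\neq0 .
\end{equation}
We say that it is in an \emph{Ising phase} if $\mu(\sigma^3_0)=0$ and $\inf_x\mu(\sigma_0^3\sigma_x^3)>0$.

\begin{theorem}\label{th.main}
Let $g$ be a metric of revolution on $\S^2$ whose Gauss curvature $K$ is not constant. There exists $\bar\beta(g)$ such that for all $\beta\ge\bar\beta(g)$, every periodic state $\mu$ satisfies the following.
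\begin{enumerate}
\item If neither pole minimises $K$, then $\mu$ is in a BKT phase.
\item If $g$ is even and the equator does not minimise $K$, then $\mu$ is in an Ising phase.
\item If $g$ is even, then in all cases $\mu$ is in a BKT phase or in an Ising phase.
\end{enumerate}
\end{theorem}

Among even metrics of revolution, therefore, only the round ones can be massive at all temperatures. The metric may be arbitrarily close to the round one, or far from it.

\begin{corollary}
Equip the ellipsoid $\{x^2+y^2+z^2/a^2=1\}$ with its intrinsic distance. At low temperature, the model is in a BKT phase if $a>1$ and in an Ising phase if $0<a<1$.
\end{corollary}

Indeed, $K=a^2$ at the poles and $K=a^{-2}$ on the equator. For comparison, with the Hamiltonian $-\sum\sigma_x\cdot\sigma_y$ it is the flattened ellipsoids $a<1$ that have a BKT phase \cite{GM}.

\subsection{General Riemannian targets.}

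The mechanism behind Theorem \ref{th.main} needs no symmetry. Let $n=\dim M$, let $\cM\subset M$ be the set where the scalar curvature is minimal, and let
\[
f_0(\beta)=\frac n2\log\frac{2\pi}\beta-\frac n2\int_{[-\pi,\pi]^2}\log(4-2\cos k_1-2\cos k_2)\frac{dk}{4\pi^2}.
\]

\begin{theorem}\label{th.select}
Let $(M,g)$ be any smooth closed connected Riemannian manifold.
\begin{enumerate}
\item As $\beta\to\infty$,
\[
\lim_{N\to\infty}\frac{\log Z}{|\T|}=f_0(\beta)-\frac{\min_M\Scal}{48\,\beta}+o(1/\beta).
\]
\item Let $U_1,\dots,U_j$ be open sets with disjoint closures whose union contains $\cM$. For $\beta$ large enough, every periodic state satisfies, for all $x,y\in\Z^2$,
\[
\mu\big(\sigma_x\text{ and }\sigma_y\text{ lie in the same }U_i\big)\ge1-\exp(-\beta^{1/500}).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Multiply the round metric by $e^{2th}$, where $h=\mathrm{Re}\,(\sigma^1+i\sigma^2)^j$, $j\ge2$, and $t>0$ is small. Then $K=e^{-2th}(1+j(j+1)th)$ has exactly $j$ minima, which are permuted by isometries. By Theorem \ref{th.select} and the ergodic decomposition, there are at least $j$ ergodic Gibbs measures at low temperature.
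\end{remark}

\begin{remark}
There is no conflict with \cite{Fri}, where the a priori volume element is adjusted along with the metric. Theorem \ref{th.select} shows that on the lattice the Riemannian volume is not the adjusted one. It leaves a potential, which takes over at a length polynomial in $\beta$, whereas the Ricci flow acts at lengths exponential in $\beta$. Curvature potentials are familiar from discretised path integrals in one dimension \cite{AD}. A marginal note in the source file of \cite{GM} credits S.~Shenker with the suggestion that confining terms might be generated.
\end{remark}

\subsection{Strategy of proof.}

Theorem \ref{th.select} is an instance of order by disorder \cite{VBCC}. As in the work of Biskup, Chayes and Kivelson \cite{BCK}, we combine a spin-wave computation with chessboard estimates. Here all ground states have the same Gaussian free energy, and the selection occurs at the next order, $1/\beta$. It is only felt by blocks of side much larger than $\sqrt\beta$, and we must first show that spins are nearly constant on such blocks.

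For the BKT phase, we condition on the latitudes as in \cite{GM}. The longitudes then form an $O(2)$-invariant model, but it is not an $XY$ model. Already on the round equator the edge weight is $e^{-\beta t^2/2}$, $|t|\le\pi$, whose Fourier coefficients eventually alternate in sign. So we have neither Ginibre's inequality nor a positive dual height function, on which \cite{FS,AHPS,vEL,DEG,Pla,GM} rely in one form or another. Aizenman's argument \cite{Aiz} needs neither, but it requires vortices to be forbidden. We proceed in four steps.
\begin{enumerate}
\item We split each edge weight so that, away from rare defects, the model is a gradient field with uniformly convex potential. The spin current satisfies a Gaussian bound, in the spirit of \cite{FSS}.
\item We show that integrating out a neighbourhood of a neutral cluster of defects preserves uniform convexity. This is iterated over all scales.
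\item In a convex environment, a net charge forces a large current around it. By the Gaussian bound, this has polynomially small probability, with an exponent of order $\beta$. This closes the induction over scales.
\item Coarse-grained longitudes are then strongly correlated at every scale. Wolff clusters and reflection positivity turn this into \eqref{e.BKT}.
\end{enumerate}
The hierarchy of defects is inspired by Fr\"ohlich and Spencer \cite{FS} and by G\'acs \cite{Gac}. Restoring convexity by a single integration is an idea of Cotar, Deuschel and M\"uller \cite{CDM,CD}. See \cite{AKM} for a renormalisation group approach to non-convex gradient fields.

\subsection{Structure of the article.}

Section \ref{s.tools} collects classical tools, and Section \ref{s.select} proves Theorem \ref{th.select}. Section \ref{s.reduce} treats the Ising phase and reduces Theorem \ref{th.main} to Proposition \ref{pr.band}. Sections \ref{s.current} to \ref{s.power} prove this proposition, following the four steps above.

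\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item On $\Z^2$, $|x|$ is the sup norm, $B(y,s)=\{x:|x-y|\le s\}$ and $x^\pm=x_1\pm x_2$. A plaquette is identified with its lower left corner.
\item A \emph{$1$-form} is an antisymmetric function of oriented edges. We write $\nabla v_{xy}=v_y-v_x$, and $\curl$ for the circulation around a plaquette. The norm $\|\cdot\|_\Gamma$ and the product $\langle\cdot,\cdot\rangle_\Gamma$ are those of $\ell^2$ on the unoriented edges of $\Gamma$. Directional derivatives are written $\partial_v$.
\item The constants $c,C>0$ do not depend on $\beta$, on $N$ or on the scale. We always take $\beta$ large, and $N$ large given everything else.
\end{itemize}

\section{Three classical tools}\label{s.tools}

\subsection{Chessboard estimates.}

The measure $\mu_N$ is reflection positive in the diagonal lines $x^\pm\in\Z$. Indeed, given the spins on the mirror, the two halves of $\T$ are independent and identically distributed up to reflection. This remains true if we add conditionally independent edge variables in a symmetric way.

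For $\ell$ a power of $2$, the lines $x^\pm\in\ell\Z$ cut $\T$ into $2|\T|/\ell^2$ closed tilted squares, called \emph{$\ell$-blocks}. Each edge lies in exactly one block, and a $1$-block is a single edge. For a function $f\ge0$ of one block, let $f_B$ be its copy in the block $B$ obtained by reflections, and set
$\z(f)=\mu_N(\prod_Bf_B)^{\ell^2/(2|\T|)}$. The chessboard estimate \cite{FILS}, \cite[Section 5]{Bis} states that for distinct blocks $B_i$,
\begin{equation}\label{e.chess}
\mu_N\Big(\prod_i (f_i)_{B_i}\Big)\le\prod_i\z(f_i).
\end{equation}
It implies that $\z$ is subadditive on events, and that $\z$ does not increase when an event is viewed as an event of a larger block. By the DLR equations, finite-dimensional marginals of $\mu_N$ converge to those of $\mu$ in total variation, so local bounds pass to the limit.

We also use the standard bound on planar effective resistances. If $\Gamma$ is a block, or a square annulus whose radii have ratio at least $2$, then
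\begin{equation}\label{e.res}
|v_x-v_y|^2\le C\log(2+\diam\Gamma)\,\|\nabla v\|_\Gamma^2\qquad(x,y\in\Gamma).
\end{equation}

\subsection{Wolff clusters.}

Let $g$ be a metric of revolution and let $\theta_x$ be the longitude of $\sigma_x$. Given the latitudes, an edge $e$ has weight $e^{-V_e(\nabla\theta_e)}$, where $V_e$ is even and $2\pi$-periodic. On a closed manifold, $d_g(p,\cdot)^2$ is Lipschitz and semiconcave uniformly in $p$. Hence, in the sense of distributions,
\begin{equation}\label{e.semi}
0\le V_e\le C\beta,\qquad |V_e'|\le C\beta,\qquad V_e''\le C\beta .
\end{equation}

Let $\tau$ be the reflection $\theta\mapsto\pi-\theta$, or the reflection in the equator if $g$ is even. If $p,p'$ are on the same side of the mirror, every path from $p$ to $\tau p'$ meets the mirror, so $d_g(p,p')\le d_g(p,\tau p')$. Given $\sigma$, open each edge $xy$ independently with probability
\[
\Big(1-e^{-\frac\beta2[d_g(\sigma_x,\tau\sigma_y)^2-d_g(\sigma_x,\sigma_y)^2]}\Big)_+ ,
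\]
and call $\P_N$ the joint law \cite{Wol}. The spins of an open cluster all lie on one side of the mirror. The weight of a closed edge is unchanged if $\tau$ is applied at one endpoint, so applying $\tau$ to a whole cluster preserves $\P_N$. Consequently, if $h:\S^2\to\R$ is odd under $\tau$ and nonnegative on one side,
\begin{equation}\label{e.wolff1}
\mu_N\big(h(\sigma_0)h(\sigma_x)\big)=\E_N\big[|h(\sigma_0)h(\sigma_x)|\,\1_{0\lr x}\big].
\end{equation}
Likewise, if $f_i$ depends on the spins in $A_i$, $|f_i|\le1$, and $f_1$ is odd under $\tau$, then
\begin{equation}\label{e.wolff2}
\mu_N(f_1f_2)\le\P_N(A_1\lr A_2).
\end{equation}

\begin{lemma}\label{l.wolff}
For the reflection $\theta\mapsto\pi-\theta$ and $x\ne0$,
\begin{gather*}
\P_N(0\lr x)\le\mu_N\big(\cos(\theta_0-\theta_x)\big),\\
0\le\mu_N\big(\cos(\theta_0-\theta_x)\mid\text{latitudes}\big)\le |x|^{-c/\beta}.
\end{gather*}
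\end{lemma}

\begin{proof}
Let $k(t)=1-2|t|/\pi$ on $[-\pi,\pi]$, extended periodically. Apply \eqref{e.wolff1} to $h=\mathrm{sign}\cos\theta$ and average over rotations. This gives $\P_N(0\lr x)=\mu_N(k(\theta_x)\mid\theta_0=0)$. The function $\cos-k$ is odd under $\tau$ and nonnegative on $[-\pi/2,\pi/2]$. Flipping the cluster of $x$ when it does not contain $0$ shows that its mean given $\theta_0=0$ is nonnegative. This proves the first line. The argument also works given the latitudes, which proves the lower bound in the second.

The upper bound is a layer argument in the style of \cite{DS}. Condition on the latitudes, and on the longitudes up to a separate rotation of each layer $\{|y|=j\}$, $0\le j<|x|$. The relative angles $t_j$ between consecutive layers are independent, and $\theta_0-\theta_x$ is their sum plus a constant. By \eqref{e.semi}, $t_j$ has a density $e^{-u}$ with $u''\le C\beta(j+1)$. Shift $t_j$ so that $\rho=\E e^{it_j}\ge0$. Integration by parts gives $\E u'^2\le C\beta(j+1)$ and
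\[
\rho^2=(\E[u'\sin t_j])^2\le C\beta(j+1)(1-\rho^2).
\]
So $\rho\le1-c/(\beta(j+1))$, and we multiply over $j$.
\end{proof}

\subsection{Uniformly convex measures.}

We use two facts from \cite{BL}. Marginals of log-concave functions are log-concave (Pr\'ekopa). Under a law proportional to $e^{-H}$ with $\mathrm{Hess}\,H\ge\mathsf A>0$, a linear function $\langle b,\cdot\rangle$ is sub-Gaussian around its mean with variance parameter $\langle b,\mathsf A^{-1}b\rangle$ (Brascamp--Lieb). We also need the coupling of Funaki and Spohn \cite{FuSp}.

\begin{lemma}\label{l.coupling}
Let $H,H'$ be $C^2$ functions on a finite-dimensional Euclidean space, with Hessians between two positive constants. There is a coupling $(v,v')$ of the laws proportional to $e^{-H}$ and $e^{-H'}$ such that, for every quadratic polynomial $\Psi$,
\[
\E\big[\partial_wH(v)-\partial_wH'(v')\big]=0,\qquad\text{where }w=(\mathrm{grad}\,\Psi)(v-v').
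\]
\end{lemma}

\begin{proof}
Run the two Langevin dynamics from equilibrium with the same Brownian motion. The time-averaged joint laws are tight, and any limit is a stationary coupling. The difference $v-v'$ is differentiable in time, and the identity says that $\frac d{dt}\E\Psi(v-v')=0$.
\end{proof}

\section{The spins stay near the minima of the curvature}\label{s.select}

In this section $M$ is arbitrary. We set
\[
\eps=\tfrac1{200},\qquad r=\beta^{4\eps},\qquad m_0=\beta^{-1},\qquad m_1=\beta^{-1/4}.
\]
Let $\ell_1$ and $\ell_2$ be the largest powers of $2$ not exceeding $\beta^{1/2-\eps}$ and $\beta^{1/2+\eps}$. Fix an open set $U\supset\cM$. An $\ell_2$-block is \emph{good} if its spins lie in $U$ and within distance $\beta^{-1/3}$ of each other. Otherwise it is \emph{bad}.

\begin{proposition}\label{pr.good}
For $\beta$ large, $\z(\text{the block is bad})\le\exp(-\beta^{\eps/2})$.
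\end{proposition}

\subsection{Step 1. The curvature term.}

In normal coordinates at $p\in M$, uniformly in $p$, the volume density is $1-\frac16\Ric(u,u)+O(|u|^3)$, and
\[
d_g(u,v)^2=|u-v|^2-\tfrac13\Rm(u,v,v,u)+O(|u|^5+|v|^5).
\]
Here $\Rm(u,v,v,u)=|u\wedge v|^2$ on the unit sphere. Write $\sigma_x=\exp_p(\phi_x/\sqrt\beta)$, and suppose $|\phi|\le r$ at the three sites $x,x+e_1,x+e_2$. The two edges between these sites and the volume density at $x$ then contribute
\begin{equation}\label{e.expand}
-\frac12\sum_{i=1,2}|\phi_{x+e_i}-\phi_x|^2+\frac1\beta P_x(\phi)+O(r^5\beta^{-3/2})
\end{equation}
to the logarithm of the weight, where
\[
P_x(\phi)=\frac16\sum_{i=1,2}\Rm(\phi_x,\phi_{x+e_i},\phi_{x+e_i},\phi_x)-\frac16\Ric(\phi_x,\phi_x).
\]

For $m\in\{m_0,m_1\}$, let $\gamma_m$ be the law of the centred $\R^n$-valued Gaussian field whose components are independent with covariance $G=(-\Delta+m^2)^{-1}$. By Fourier transform,
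\begin{equation}\label{e.gauss}
\frac1{|\T|}\log\int e^{-\frac12\|\nabla\phi\|^2-\frac12m_0^2\|\phi\|^2}\prod_x\frac{d\phi_x}{\beta^{n/2}}=f_0+O(\beta^{-2}\log\beta).
\end{equation}
Put $\mathsf a=G(0,0)=O(\log\beta)$ and $\mathsf b=G(0,0)-G(0,e_1)=(1-m^2\mathsf a)/4$. For $\zeta\sim\gamma_m$ and a constant field $w$, Wick's formula gives
\begin{align*}
\E P_x(w+\zeta)&=\tfrac13\big[2\mathsf b\Ric(w,w)+(2\mathsf{ab}-\mathsf b^2)\Scal(p)\big]-\tfrac16\big[\Ric(w,w)+\mathsf a\Scal(p)\big]\\
&=\frac{4\mathsf b-1}6\big[\Ric(w,w)+\mathsf a\Scal(p)\big]-\frac{\mathsf b^2}3\Scal(p).
\end{align*}
Both the dependence on $w$ and the divergent term $\mathsf a$ cancel as $m\to0$. For any deterministic field $w$ with $|w|\le2r$, we deduce
\begin{equation}\label{e.wick}
\E P_x(w+\zeta)=-\frac{\Scal(p)}{48}+O\Big(r^2m^2\log\beta+r^3\sum_i|w_{x+e_i}-w_x|\Big).
\end{equation}

\subsection{Step 2. The free energy of a small ball.}

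Let $Z(p)$ be the contribution to $Z$ of the configurations with all spins within distance $r/\sqrt\beta$ of $p$.

\begin{lemma}\label{l.free}
Uniformly in $p$,
\[
\frac{\log Z(p)}{|\T|}-C\beta^{-7/6}\le f_0-\frac{\Scal(p)}{48\beta}\le\frac{\log Z}{|\T|}+C\beta^{-7/6}.
\]
\end{lemma}

\begin{proof}
For the second inequality, let $\Theta$ be the radial map of $\R^n$ which is the identity on the ball of radius $r$ and sends the radius $t\ge r$ to $r+1-e^{r-t}$. Restrict $Z$ to the configurations $\sigma_x=\exp_p(\Theta(\phi_x)/\sqrt\beta)$, change variables, and apply Jensen's inequality with respect to $\gamma_{m_0}$. The mass term has a favourable sign. Where $|\phi|\le r$ at the three sites, we use \eqref{e.expand}. The complementary event has probability $O(e^{-r})$, and on it all terms, including $\log\det D\Theta$, are bounded by a polynomial in $\beta$ and $|\phi|$. We conclude by \eqref{e.gauss} and \eqref{e.wick} with $w=0$.

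For the first inequality, inserting the mass $m_0$ costs at most $m_0^2r^2$ per site. It therefore suffices to bound
\begin{equation}\label{e.tobound}
\gamma_{m_0}\Big[\1_{\max|\phi|\le r}\exp\Big(\frac1\beta\sum_xP_x(\phi)\Big)\Big].
\end{equation}
Write $\phi=\zeta+\psi$, with $\zeta\sim\gamma_{m_1}$ and $\psi$ an independent Gaussian field. The covariance operator of $\nabla\psi$ is at most the identity, and the formula for $\mathsf b$ gives $\E|\nabla\psi_e|^2\le Cm_1^2\log\beta$. Let $\Pi$ be the projection of $\R^n$ onto the ball of radius $2r$, and let $k(u)=\min(1,(|u|-r+1)_+)$. If $\max|\phi|\le r$, then
\[
P_x(\phi)\le\hat P_x:=P_x(\Pi\zeta+\Pi\psi)+Cr^4\sum_{y\in\{x,x+e_1,x+e_2\}}k(\zeta_y).
\]
Indeed, either $|\zeta|\le r$ at the three sites and the projections do nothing, or the last sum is at least $1$.

The partial derivatives of $\sum_x\hat P_x$ in $\zeta$ are $O(r^4)$, and $\zeta$ has covariance at most $m_1^{-2}$. By Gaussian concentration and \eqref{e.wick},
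\[
\log\E_\zeta\, e^{\frac1\beta\sum_x\hat P_x}\le|\T|\Big(-\frac{\Scal(p)}{48\beta}+\frac{Cr^2m_1^2\log\beta}\beta+\frac{Cr^8}{\beta^2m_1^2}\Big)+\frac{Cr^3}\beta\sum_e|\nabla\psi_e| .
\]
Here the truncation of $\zeta$ and the terms $k(\zeta_y)$ change the mean by less than any power of $1/\beta$. By Gaussian concentration again, averaging the exponential of the last term over $\psi$ costs at most $Cr^3m_1\beta^{-1}\sqrt{\log\beta}+Cr^6\beta^{-2}$ per site. All the errors are $O(\beta^{-7/6})$, which gives the required bound on \eqref{e.tobound}.
\end{proof}

\subsection{Step 3. Small oscillation.}

\begin{lemma}\label{l.osc}
The event that the spins of an $\ell_1$-block have diameter at least $\beta^{-1/2+\eps}$ has $\z\le\exp(-c\beta^\eps)$.
\end{lemma}

\begin{proof}
Since $Z\ge(c\beta^{-n/2})^{|\T|}$, the event that an edge has $d_g(\sigma_x,\sigma_y)\ge\beta^{-1/2+\eps/2}$ has $\z\le C\beta^{n/4}e^{-\beta^\eps/2}$. If the block has no such edge, its spins have diameter at most $\beta^{-\eps/2}$.

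Now decompose dyadically according to the diameter, and use a $\beta^{-1/2}$-net of $M$. By subadditivity, it suffices to treat polynomially many events of the following form. All spins of the block are within $3\rho$ of a given point $p$, and a given normal coordinate at $p$ satisfies $u_x^i-u_y^i\ge c\rho$ at two given sites. Here $\beta^{-1/2+\eps}\le\rho\le\beta^{-\eps/2}$.

When all the reflected events occur, every spin of $\T$ is in this ball. There, $d_g(u,v)^2\ge(1-C\rho^2)|u-v|^2$ and the volume density is at most $1+C\rho^2$. Up to a factor $e^{C\rho^2|\T|}$, the weight is thus at most the Gaussian weight in \eqref{e.gauss}, with $\beta$ replaced by $(1-C\rho^2)\beta$. Under this Gaussian law, the sum of the reflected differences $u^i_x-u^i_y$ has variance at most $C\beta^{-1}\log\beta$ times the number of blocks, by \eqref{e.res}. Also $\log Z\ge|\T|(f_0-C/\beta)$ by Lemma \ref{l.free}. Hence
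\[
\z\le\exp\Big(C\ell_1^2\rho^2-\frac{c\beta\rho^2}{\log\beta}\Big)\le\exp(-\beta^\eps).\qedhere
\]
\end{proof}

\subsection{Step 4. Conclusion.}\label{ss.sea}

Suppose that no $\ell_1$-block inside an $\ell_2$-block satisfies the event of Lemma \ref{l.osc}. Then the spins of the larger block have diameter at most $4\beta^{-1/2+3\eps}$. They are therefore all within $r/\sqrt\beta$ of some point $p$ of the net. Call this event $E_p$. By Lemma \ref{l.free},
\[
\z(E_p)=\Big(\frac{Z(p)}Z\Big)^{\ell_2^2/(2|\T|)}\le\exp\Big(-\frac{\ell_2^2}2\Big[\frac{\Scal(p)-\min\Scal}{48\beta}-C\beta^{-7/6}\Big]\Big).
\]
If the ball around $p$ is not contained in $U$, this is at most $\exp(-c\beta^{2\eps})$. Summing over $p$ proves Proposition \ref{pr.good}.

\begin{proof}[Proof of Theorem \ref{th.select}]
The sure event has $\z=1$, so by subadditivity $\z(E_p)\ge\beta^{-n}$ for some $p$. For this $p$ we have $\log Z\le\log Z(p)+C|\T|\ell_2^{-2}\log\beta$. Together with Lemma \ref{l.free}, this proves (1).

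For (2), take $U=\bigcup_i U_i$. By \eqref{e.chess}, any $k$ given blocks are all bad with probability at most $\exp(-k\beta^{\eps/2})$. Call \emph{island} a $*$-connected component of bad blocks together with the blocks it encloses. By the Peierls argument, $\mu$-almost surely all islands are finite, and the blocks in no island form an infinite connected set of good blocks. We call this set the \emph{sea}. A given block lies in the sea with probability at least $1-C\exp(-\beta^{\eps/2})$. All spins of the sea lie in the same $U_i$.
\end{proof}

\section{The Ising phase and the proof of Theorem \ref{th.main}}\label{s.reduce}

A \emph{band} is the closed region of $\S^2$ between two parallels, neither of which is a pole.

\begin{proposition}\label{pr.band}
Let $g$ be a metric of revolution and let $\cA$ be a band whose boundary does not meet $\cM$. For $\beta$ large, every periodic state with $\mu(\sigma_0\in\cA)\ge\frac12$ is in a BKT phase.
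\end{proposition}

\begin{proof}[Proof of Theorem \ref{th.main} using Proposition \ref{pr.band}]
For (1), choose a band containing $\cM$ in its interior, and apply Theorem \ref{th.select} and Proposition \ref{pr.band}.

Now let $g$ be even. The complement of $\cM$ is open and nonempty, so there is $a\in(0,1)$ such that the boundary of $\cA=\{|\sigma^3|\le a\}$ avoids $\cM$. If $\mu(\sigma_0\in\cA)\ge\frac12$, then $\mu$ is in a BKT phase. Otherwise, let $h=\mathrm{sign}(\sigma^3)\1_{\cA^c}$. Theorem \ref{th.select} gives $\mu(h(\sigma_0)h(\sigma_x))\ge\frac13$ for all $x$. Applying \eqref{e.wolff1} to both $h$ and $\sigma^3$, we obtain $\mu(\sigma_0^3\sigma_x^3)\ge a^2/3$. This proves (3). In case (2) we may take $\cA$ disjoint from $\cM$, and then only the second alternative is possible.
\end{proof}

From now on $g$, $\cA$ and $\mu$ are as in Proposition \ref{pr.band}. Good blocks are defined with $U$ the complement of a small closed neighbourhood of $\partial\cA$. The spins of the sea are then either all inside $\cA$ or all outside. Let $\mathcal E$ be the event that they are inside. It has probability at least $0.49$.

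\section{A Gaussian bound on the current}\label{s.current}

\subsection{Regular and singular edges.}

Call an edge $xy$ \emph{eligible} if $\sigma_x,\sigma_y\in\cA$ and $|\sigma^3_x-\sigma_y^3|\le\delta$. Since $\cA$ avoids the poles, we can fix $\delta\in(0,\frac1{10})$ such that, on eligible edges, $V_e$ is smooth and $V_e''\ge c\beta$ on $[-3\delta,3\delta]$.

\begin{lemma}\label{l.split}
There is a constant $\Lambda\ge1$ such that, for $\beta$ large, we can write
\[
e^{-V_e(t)}=\sum_{\eta\in t+2\pi\Z}\Big(e^{-U_e^{\mathrm{reg}}(\eta)}+e^{-U_e^{\mathrm{sing}}(\eta)}\Big),
\]
where the first term is omitted if $e$ is not eligible, and the following hold.
\begin{enumerate}
\item Both potentials are even and have second derivative at most $\Lambda\beta$.
\item $U_e^{\mathrm{reg}}$ is smooth with second derivative at least $\beta/\Lambda$, and $|U_e^{\mathrm{sing}}(\eta)-\eta^2/2|\le\Lambda\beta$.
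\item The terms with $|\eta|\ge s$ form a fraction at most $Ce^{-s^2/4}$ of the sum. If $e$ is eligible and $|t|\le\delta/2$, the term $e^{-U_e^{\mathrm{reg}}(t)}$ forms a fraction at least $1-e^{-c\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be eligible. Interpolating between $V_e''$ and its upper bound in \eqref{e.semi}, we find a smooth even function $\hat V\ge V_e$ on $\R$ with $\hat V=V_e$ on $[-2\delta,2\delta]$ and $c\beta\le\hat V''\le C\beta$. Let $\mathcal N$ be a standard Gaussian variable, and set
\[
p(\eta)=\P\big(|\eta+\mathcal N/\sqrt\beta|\le\delta\big),\qquad W=e^{-U_e^{\mathrm{reg}}}=e^{-\hat V}p .
\]
The function $p$ is log-concave. Both $p$ and $1-p$ are Gaussian convolutions of nonnegative functions, so their logarithms have second derivative at least $-\beta$. This gives the bounds on $U_e^{\mathrm{reg}}$. Also $|W^{(j)}(\eta)|\le C\beta^2(1+\eta^2)e^{-V_e(\eta)}p(\eta)$ for $j\le2$.

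Consider the periodic remainder $W_1(t)=e^{-V_e(t)}-\sum_{k\in\Z}W(t+2\pi k)$. We write it as $e^{-u}-B$ in two overlapping regions:
\begin{itemize}
\item for $|t|<2\delta$, with $e^{-u}=e^{-V_e}(1-p)$ and $B=\sum_{k\ne0}W(\cdot+2\pi k)$;
\item for $\frac32\delta<t<2\pi-\frac32\delta$, with $u=V_e$ and $B=\sum_{k}W(\cdot+2\pi k)$.
\end{itemize}
In both regions $|u|,|u'|,u''\le C\beta$, and $|B|,|B'|,|B''|\le e^{-c\beta}e^{-u}$. Hence $e^{-C\beta}\le W_1\le1$ and
\[
(\log W_1)''=\frac{u'^2-u''-e^uB''}{1-e^uB}-\Big(\frac{u'+e^uB'}{1-e^uB}\Big)^2\ge-C\beta .
\]
If $e$ is not eligible, let $W_1=e^{-V_e}$. In all cases, set
\[
e^{-U_e^{\mathrm{sing}}(\eta)}=W_1(\eta)\,\frac{e^{-\eta^2/2}}{\sum_ke^{-(\eta+2\pi k)^2/2}} .
\]
This proves (1) and (2). Item (3) follows from $W\le e^{-V_e}p$, with equality on $[-2\delta,2\delta]$.
\end{proof}

Given $\sigma$, we pick independently on each edge one term of the sum for $t=\nabla\theta_e$, with probability proportional to its value. This labels the edge \emph{regular} or \emph{singular}, and defines a real $1$-form $\eta\equiv\nabla\theta$ mod $2\pi$. We write $U_e$ for the chosen potential and $\P$ for the law of this \emph{decorated} configuration. Given latitudes and labels, $(\theta,\eta)$ has Gibbs weight $\prod_ee^{-U_e(\eta_e)}$ with respect to Lebesgue measure on $\theta$ and counting measure on $\eta$. Define the \emph{vorticity} and the \emph{current} by
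\[
\nu=\frac1{2\pi}\curl\eta\in\Z,\qquad J_e=U_e'(\eta_e).
\]

\subsection{The bound.}

\begin{lemma}\label{l.current}
For every finitely supported $1$-form $a$, we have $\E e^{\langle J,a\rangle}\le e^{\Lambda\beta\|a\|^2/2}$.
\end{lemma}

\begin{proof}
We work on $\T$. The change of variables $(\theta,\eta)\mapsto(\theta-v,\eta-\nabla v)$ and Lemma \ref{l.split}(1) give
\[
1=\E\exp\sum_e\big(U_e(\eta_e)-U_e(\eta_e-\nabla v_e)\big)\ge\E\exp\Big(\langle J,\nabla v\rangle-\frac{\Lambda\beta}2\|\nabla v\|^2\Big).
\]
This is the claim for gradients. Now orient all edges from even to odd sites. Diagonal reflections preserve this orientation, and $\sum_eJ_e=\langle J,\nabla\1_{\mathrm{odd}}\rangle$. So for $1$-blocks, $\z(e^{sJ_e})\le e^{\Lambda\beta s^2/2}$ for all $s\in\R$. We conclude by \eqref{e.chess}.
\end{proof}

This argument is the reason for using tilted tori.

\section{Integrating out neutral defects preserves convexity}\label{s.convex}

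\subsection{The hierarchy of defects.}

Let $A$ be a large integer, depending only on $\Lambda$, to be fixed in the proof of Proposition \ref{pr.convex}. Set $b=20A$, $Q=6b$ and
\[
L_0=\lceil\beta\rceil,\qquad d_k=L_k^2,\qquad R_k=L_k^A,\qquad D_k=L_k^{10A},\qquad L_{k+1}=L_k^b .
\]
The \emph{$t$-components} of a set are obtained by joining points at distance at most $t$.

\begin{definition}\label{d.defects}
Let $\cB_0$ be the set of plaquettes with a singular side or with $\nu\neq0$. At stage $k$, the $d_k$-, $R_k$- and $D_k$-components of $\cB_k$ are called \emph{clusters}, \emph{clumps} and \emph{groups}. A group is \emph{removed} if it has at most $Q$ clusters and each such cluster $X$ satisfies
\[
\diam X\le2Qd_k,\qquad \max_X|\nu|\le L_k,\qquad\sum_X\nu=0 .
\]
The union of the other groups is $\cB_{k+1}$.
\end{definition}

We define partitions $\mathcal P_k$ of the edges into \emph{cells}. The cells of $\mathcal P_0$ are the single edges. For each clump $Y$ removed at stage $k$, merge the cells of $\mathcal P_k$ that have a vertex within distance $R_k/4$ of $Y$. This gives $\mathcal P_{k+1}$, and we say that the merged cell is \emph{created at stage $k$}. By induction, cells of $\mathcal P_k$ have diameter at most $L_k$, so no cell is claimed by two clumps. We record three properties.
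\begin{enumerate}
\item[(C1)] A cell created at stage $j$ has diameter at most $3QR_j$. Its bounding rectangle is at distance at least $D_j/2$ from $\cB_{j+1}$.
\item[(C2)] The cells of $\mathcal P_k$, other than single edges, that meet a square of side $s\ge L_k$ satisfy $\sum(\diam\Gamma)^4\le s^2/\beta$. Indeed, a square of side $D_j$ meets at most one group of stage $j$, so stage $j$ contributes at most $CQ(s/D_j)^2$ cells.
\item[(C3)] Whether $x\in\cB_k$, and which cells of $\mathcal P_k$ contain $x$, is determined by the decorated configuration in $B(x,L_k)$. This follows by induction, since groups removed at stage $j$ have diameter at most $2QD_j$.
\end{enumerate}

Let $X$ be a removed cluster. Since it is neutral, there is an integer $1$-form $\xi_X$, supported in its bounding rectangle, with $\curl\xi_X=\nu\1_X$. We obtain it by routing the charges along a fixed spanning tree of the plaquettes of this rectangle. Then $\xi_X$ is linear in $\nu|_X$ and $|\xi_X|\le\sum_X|\nu|$. Its support lies in the cell created around $X$.

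Let $\mathcal G_k$ be generated by the latitudes, the labels, the sets $\cB_0,\dots,\cB_k$ and $\nu|_{\cB_k}$. Conditioning on $\mathcal G_k$ fixes $\nu$ outside the clusters removed before stage $k$. On these clusters it imposes \emph{separate} constraints
\[
\nu|_X\in\mathcal N_X,\qquad\text{with }\mathcal N_X\text{ finite and }\mathcal N_X=-\mathcal N_X .
\]
To see this, note that the conditions for removal concern one cluster at a time. A group that survives stage $j$ lies within a single cluster of stage $j+1$, because $D_j\le d_{j+1}$. So the fact that it survives concerns only $\nu|_{\cB_k}$ or one cluster removed later.

\subsection{The effective Hamiltonian of a cell.}

Let $\Gamma$ be a created cell. Let $\partial\Gamma$ be the set of its vertices that also belong to an edge outside $\Gamma$. Its other vertices are \emph{interior}. For $\psi:\partial\Gamma\to\R$, define
\begin{equation}\label{e.HGamma}
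e^{-H_\Gamma(\psi)}=\sum_\nu\int\prod_{e\in\Gamma}e^{-U_e(\eta_e)}\,d\phi,\qquad\eta=\nabla\phi+2\pi\sum_X\xi_X .
\end{equation}
Here $X$ runs over the removed clusters in $\Gamma$, and $\nu$ over $\prod_X\mathcal N_X$. We integrate over the interior values of $\phi$, with $\phi=\psi$ on $\partial\Gamma$. Let $\E_\psi$ be the corresponding expectation. The function $H_\Gamma$ is even. For $v:\partial\Gamma\to\R$, let $\mathcal D_\Gamma(v)$ be the minimum of $\|\nabla v\|^2_\Gamma$ over extensions of $v$, attained by the harmonic extension.

\begin{proposition}\label{pr.convex}
Let $\lambda_0=1/\Lambda$ and $\lambda_{k+1}=\lambda_k-1/L_k\ge1/(2\Lambda)$. If $\Gamma$ is created at stage $k$, then $H_\Gamma$ is $C^2$ and, for all $\psi$ and $v$,
\[
\lambda_{k+1}\,\beta\,\mathcal D_\Gamma(v)\le\partial_v^2H_\Gamma(\psi)\le\Lambda\beta\,\mathcal D_\Gamma(v).
\]
Moreover $\partial_vH_\Gamma(\psi)=\langle\E_\psi J,\nabla v\rangle_\Gamma$ for every extension of $v$.
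\end{proposition}

It is convenient to refill the cell with a free field. Let $\phi^\circ$ be $\phi$ minus the harmonic extension of $\phi|_{\partial\Gamma}$, and set
\[
\tilde H_\Gamma(\nabla\phi)=H_\Gamma(\phi|_{\partial\Gamma})+\frac\beta{2\Lambda}\|\nabla\phi^\circ\|_\Gamma^2 .
\]
This depends only on $\nabla\phi|_\Gamma$. Integrating $e^{-\tilde H_\Gamma}$ over the interior values returns $e^{-H_\Gamma}$ up to a constant. For a single edge we set $\tilde H_e=U_e$. Since $\phi^\circ$ and the harmonic part are orthogonal, the proposition at the stages before $k$ gives
\begin{equation}\label{e.ell}
\lambda_k\beta\|\nabla v\|^2_{\Gamma'}\le\partial_v^2\tilde H_{\Gamma'}\le\Lambda\beta\|\nabla v\|_{\Gamma'}^2
\end{equation}
for every cell $\Gamma'\in\mathcal P_k$ other than a singular edge. For $k=0$ this is Lemma \ref{l.split}.

\begin{proof}[Proof of Proposition \ref{pr.convex}]
We argue by induction on $k$, so \eqref{e.ell} is available. Write $d=d_k$ and $R=R_k$. In this proof, $d^C$ denotes a power of $d$ with an absolute exponent. Such powers absorb $\beta$ and all constants depending on $Q$ and $\Lambda$.

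\smallskip\noindent\textbf{Step 1.} \emph{Upper bound.}
Let $Y$ be the clump of $\Gamma$ and $\Sigma$ the set of singular sides of its plaquettes. By (C1), the edges of $\Sigma$ are cells of $\mathcal P_k$. We call \emph{subcells} the other cells $\Gamma'$ of $\mathcal P_k$ in $\Gamma$. None of them is a singular edge, so they all satisfy \eqref{e.ell}. Let $\mathcal Z$ be the space of $1$-forms supported within distance $3Qd$ of $Y$ whose curl vanishes outside $Y$. By (C1), each such form is a gradient on every subcell. This applies to $\xi=\sum_{X\subset Y}\xi_X$. Summing first inside the subcells in \eqref{e.HGamma}, we get, up to a constant,
\begin{equation}\label{e.rec}
e^{-H_\Gamma(\psi)}=\sum_{\nu|_Y}\int\exp\Big(-\sum_{\Gamma'}\tilde H_{\Gamma'}(\omega)-\sum_{e\in\Sigma}U_e(\omega_e)\Big)d\phi,\qquad\omega=\nabla\phi+2\pi\xi .
\end{equation}
As $\Sigma$ does not touch $\partial\Gamma$, this shows that $H_\Gamma$ is $C^2$. Shifting $\phi$ in \eqref{e.HGamma} by any extension of $v$ and using Jensen's inequality gives
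\[
H_\Gamma(\psi+v)\le H_\Gamma(\psi)+\langle\E_\psi J,\nabla v\rangle_\Gamma+\tfrac12\Lambda\beta\|\nabla v\|_\Gamma^2 .
\]
This proves the formula for $\partial_vH_\Gamma$ and the upper bound.

\smallskip\noindent\textbf{Step 2.} \emph{Freezing the defects.}
Choose a root in each connected component of $\Sigma$. Let $h=\phi-\phi(\text{root})$ on each component, and $h=0$ elsewhere. Then $\zeta=2\pi\xi+\nabla h$ belongs to $\mathcal Z$ and $\omega=\zeta+\nabla\phi'$, where $\phi'=\phi-h$ is \emph{flat}, meaning that $\nabla\phi'=0$ on $\Sigma$. Therefore
\[
e^{-H_\Gamma(\psi)}=\int e^{-F(\psi,\zeta)}\varrho(d\zeta),\qquad e^{-F(\psi,\zeta)}=\int\exp\Big(-\sum_{\Gamma'}\tilde H_{\Gamma'}(\zeta+\nabla\phi')\Big)d\phi' .
\]
Here $\varrho$ does not depend on $\psi$, and $\phi'$ ranges over the flat functions equal to $\psi$ on $\partial\Gamma$. The function $F$ is defined for all $\zeta\in\mathcal Z$. By \eqref{e.ell} and Pr\'ekopa's theorem, $\partial_v^2F\ge\lambda_k\beta\mathcal D_\Gamma(v)$. Hence
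\begin{equation}\label{e.hess}
\partial_v^2H_\Gamma(\psi)\ge\lambda_k\beta\,\mathcal D_\Gamma(v)-\Var\big(\partial_vF(\psi,\zeta)\big),
\end{equation}
where $\zeta$ is distributed according to \eqref{e.rec}. It remains to bound the variance.

\smallskip\noindent\textbf{Step 3.} \emph{The defects fluctuate at most polynomially.}
We claim that two independent copies of $\zeta$ satisfy, uniformly in $\psi$,
\begin{equation}\label{e.zeta}
\E\|\zeta-\zeta'\|^2\le d^C .
\end{equation}
The form $\zeta$ is a linear function of $(\xi,\omega|_\Sigma)$ with norm at most $d^C$, and $\|\xi\|\le d^C$. So it suffices to show that $\Var(\omega_e)\le d^C$ for $e\in\Sigma$.

Fix $\nu|_Y$, and let $\gamma_\nu$ be the law obtained from \eqref{e.rec} by replacing $U_e(\omega_e)$ with $\omega_e^2/2$ on $\Sigma$. Its Hessian lies between $\|\nabla v\|^2_\Gamma$ and $\Lambda\beta\|\nabla v\|_\Gamma^2$. Thus $\omega_e$ is sub-Gaussian under $\gamma_\nu$ with variance parameter $1$. By Lemma \ref{l.split}(2), the true law given $\nu|_Y$ has density at most $e^{2\Lambda\beta|\Sigma|}$ with respect to $\gamma_\nu$. Jensen's inequality, applied to $\exp(\frac14(\omega_e-\gamma_\nu(\omega_e))^2)$, gives
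\[
\E\big[(\omega_e-\gamma_\nu(\omega_e))^2\,\big|\,\nu|_Y\big]\le d^C.
\]
Next couple $\gamma_\nu$ and $\gamma_{\nu'}$ by Lemma \ref{l.coupling}, with $\Psi$ the squared norm. Since $\nabla(\phi-\phi')=\omega-\omega'-2\pi(\xi-\xi')$ for the two copies, the Hessian bounds give
\[
\E\|\omega-\omega'\|^2\le2\pi\Lambda\beta\|\xi-\xi'\|\,\E\|\omega-\omega'\| .
\]
So $|\gamma_\nu(\omega_e)-\gamma_{\nu'}(\omega_e)|\le d^C$, and \eqref{e.zeta} follows.

\smallskip\noindent\textbf{Step 4.} \emph{The defects hardly feel the boundary.}
Fix $\zeta\in\mathcal Z$. Flattening the harmonic extension of $v$ as in Step 2 gives a flat extension $\hat v$ with $\|\nabla\hat v\|^2_\Gamma\le d^C\mathcal D_\Gamma(v)$. Apply Lemma \ref{l.coupling} in the space of flat functions vanishing on $\partial\Gamma$, to couple the fields $\phi'$ with boundary values $\psi+v$ and $\psi$. Let $u$ be their difference. The choice $\Psi=\frac12\sum_x(u_x-\hat v_x)^2$ and \eqref{e.ell} give
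\begin{equation}\label{e.total}
\E\|\nabla u\|^2_\Gamma\le4\Lambda^4\|\nabla\hat v\|^2_\Gamma\le d^C\mathcal D_\Gamma(v).
\end{equation}

We now use Widman's hole-filling argument \cite{Wid}. Fix $y\in Y$. Let $\mathsf e(s)$ be the sum of $\E\|\nabla u\|_{\Gamma'}^2$ over the subcells meeting $B(y,s)$. Consider the radii $s=5^jQd\le R/25$ with $j\ge1$. For all but $CQ$ of them, $B(y,5s)\setminus B(y,s)$ contains no vertex of $\Sigma$. For such $s$, take $0\le\chi\le1$ equal to $1$ on $B(y,2s)$ and to $0$ outside $B(y,3s)$, with $|\nabla\chi|\le1/s$. Set
\[
\bar u=\frac{\sum\chi u}{\sum\chi},\qquad\Psi=\frac12\sum\chi(u-\bar u)^2 .
\]
The function $w=\chi(u-\bar u)$ is flat and vanishes on $\partial\Gamma$, so it is the gradient of $\Psi$. On the subcells meeting $B(y,s)$ we have $\nabla w=\nabla u$. The Poincar\'e inequality in $B(y,4s)$ gives $\E\|\nabla w\|^2\le C\mathsf e(5s)$. By Lemma \ref{l.coupling} and \eqref{e.ell},
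\[
\mathsf e(s)\le C\Lambda^2\sqrt{\mathsf e(5s)-\mathsf e(s)}\,\sqrt{\mathsf e(5s)}
\]
with $C$ absolute. Hence $\mathsf e(s)\le5^{-\vartheta}\mathsf e(5s)$, where $\vartheta\in(0,1)$ depends only on $\Lambda$. Iterating and using \eqref{e.total}, we get $\mathsf e(5Qd)\le d^CR^{-\vartheta}\mathcal D_\Gamma(v)$.

Every $\dot\zeta\in\mathcal Z$ is supported in at most $Q$ boxes $B(y,5Qd)$ with $y\in Y$, and $\partial_{\dot\zeta}F$ is the mean of $\sum_{\Gamma'}\partial_{\dot\zeta}\tilde H_{\Gamma'}$. The upper bound in \eqref{e.ell} therefore gives
\[
|\partial_{\dot\zeta}F(\psi+v,\zeta)-\partial_{\dot\zeta}F(\psi,\zeta)|^2\le d^CR^{-\vartheta}\|\dot\zeta\|^2\mathcal D_\Gamma(v).
\]
The same bound follows for $|\partial_v\partial_{\dot\zeta}F|^2$. By \eqref{e.zeta}, the variance in \eqref{e.hess} is at most $d^CR^{-\vartheta}\mathcal D_\Gamma(v)$. This is at most $L_k^{-1}\mathcal D_\Gamma(v)$ as soon as $A\ge(2C+1)/\vartheta$. This fixes $A$, independently of $Q$.
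\end{proof}

\subsection{The convexified field.}\label{ss.field}

Fix $k$ and let $\omega^0=\eta-2\pi\sum_X\xi_X$, where $X$ runs over the clusters removed before stage $k$. Then $\omega^0\equiv\nabla\theta$ mod $2\pi$ and $\curl\omega^0=2\pi\nu\1_{\cB_k}$. By (C1), we can write $\omega^0=\nabla\phi$ on each created cell $\Gamma\in\mathcal P_k$. Independently in each such cell, replace $\phi^\circ$ by a Gaussian field vanishing on $\partial\Gamma$, with weight $\exp(-\frac\beta{2\Lambda}\|\nabla\phi^\circ\|^2_\Gamma)$. Call $\omega$ the resulting $1$-form. Define
\[
\tilde J=\E_{\phi|_{\partial\Gamma}}J+\frac\beta\Lambda\nabla\phi^\circ\ \text{ on created cells},\qquad\tilde J=J\ \text{ on single edges}.
\]
These fields have the following properties.
\begin{enumerate}
\item[(P1)] $\curl\omega=2\pi\nu\1_{\cB_k}$.
\item[(P2)] Let $\Omega\subset\Z^2$ be finite. Condition on $\mathcal G_k$ and on the class $\{\omega_*+\nabla v:v\in\R^\Omega\}$ of $\omega$. Then $v$ has density proportional to $\exp(-\sum_\Gamma\tilde H_\Gamma(\omega_*+\nabla v))$, the sum being over the cells of $\mathcal P_k$ meeting $\Omega$.
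\item[(P3)] On each cell $\Gamma$ other than a singular edge, $\tilde J$ is an odd function of $\omega|_\Gamma$ and $\partial_v\tilde H_\Gamma=\langle\tilde J,\nabla v\rangle_\Gamma$.
\item[(P4)] $\E e^{\langle\tilde J,a\rangle}\le e^{\Lambda\beta\|a\|^2}$ for every deterministic finitely supported $a$.
\end{enumerate}
Property (P2) follows from the DLR equations. Since the constraints $\mathcal N_X$ are separate, summing over the contents of a cell produces $e^{-H_\Gamma}$, and refilling it produces $e^{-\tilde H_\Gamma}$. Property (P3) follows from Proposition \ref{pr.convex}. For (P4), the first term of $\tilde J$ is the conditional expectation of $J$ given $\mathcal G_k$ and the class of $\omega^0$ modulo changes at interior vertices. The second term is conditionally a centred Gaussian with covariance at most $\beta/\Lambda$. So (P4) follows from Jensen's inequality and Lemma \ref{l.current}.

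\section{Charged defects are sparse}\label{s.charged}

\subsection{The current controls the mean gradient.}

A \emph{$k$-annulus} is a set $\mathsf A=\{x:s\le|x-y|\le t\}$ with $s\ge L_k$ and $t\ge s^{1+1/(3Q^2)}$. Thus $\log(t/s)\ge c\log t$, where constants may now depend on $Q$. It is \emph{clean} if it does not meet $\cB_k$. Its \emph{charge} is then the sum $q$ of $\nu$ over $\cB_k\cap B(y,s)$.

Write $|x-y|=s(t/s)^\tau$. Let $\kappa_x=1$ for $\tau\in[\frac25,\frac35]$ and $\kappa_x=0$ for $\tau\notin[\frac15,\frac45]$, with linear interpolation in $\tau$. The set $\{\kappa=1\}$ is the \emph{core} of $\mathsf A$. If a $1$-form $a$ has circulation $2\pi q$ around each square loop of the core, then Cauchy--Schwarz on each loop gives
\begin{equation}\label{e.vortex}
\|a\|^2_{\mathrm{core}}\ge c\,q^2\log t .
\end{equation}

\begin{lemma}\label{l.energy}
Let $\mathsf A_1,\dots,\mathsf A_m$ be disjoint $k$-annuli. Let $\mathcal H$ be the conditioning in {\rm(P2)} for $\Omega=\bigcup_i\{\kappa^{(i)}>0\}$. There are random variables $T_i\ge0$ with $\E\exp(c\sum_iT_i)\le C^m$ such that, whenever $\mathsf A_i$ is clean,
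\[
\beta\,\big\|\E[\omega\mid\mathcal H]\big\|^2_{\mathrm{core}(\mathsf A_i)}\le C\,\E[T_i\mid\mathcal H].
\]
\end{lemma}

\begin{proof}
The cells meeting $\{\kappa^{(i)}>0\}$ lie inside $\mathsf A_i$, so the law given $\mathcal H$ factorises over the annuli. Fix a clean annulus and drop the index. Until the last step, we work conditionally on $\mathcal H$. All the cells involved satisfy \eqref{e.ell}.

\smallskip\noindent\textbf{Step 1.} \emph{Coupling with the mirror image.}
Since the $\tilde H_\Gamma$ are even, $-\omega$ has the same Hamiltonian as $\omega$, in the class of $-\omega_*$. Use Lemma \ref{l.coupling} to couple $\omega$ with a copy $\omega'$ of $-\omega$, for the Euclidean norm $\sum_x\mathsf m_xv_x^2$ with $\mathsf m_x=|x-y|^{-2}$. Set
\[
\varpi=\omega-\omega',\qquad I=\tilde J-\tilde J',\qquad\chi_{xx'}=\kappa_x\kappa_{x'},\qquad\mathsf E=\sum_e\chi_e\varpi_e^2 .
\]
Let $\alpha$ be the increment of the polar angle around the centre of the plaquette $y$, so that $|\alpha_{xx'}|\le C/|x-y|$. By (P1), $\varpi=2q\alpha+\nabla u$ in the annulus, for some function $u$. By \eqref{e.vortex},
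\begin{equation}\label{e.Ebounds}
q^2\sum_e\chi_e\alpha_e^2\le C\mathsf E,\qquad\text{and hence}\qquad\|u\|_*^2:=\sum_e\chi_e(\nabla u_e)^2\le C\mathsf E .
\end{equation}
Let $\bar u=\sum\mathsf m\kappa^2u/\sum\mathsf m\kappa^2$ and $w=u-\bar u$. The choice $\Psi=\frac12\sum\mathsf m\kappa^2w^2$ and (P3) give $\E\langle I,\nabla(\kappa^2w)\rangle=0$. We have the product rule
\[
\nabla(\kappa^2w)=\chi\nabla u+\mathsf Ku,\qquad(\mathsf Ku)_{xx'}:=(\kappa_xw_x+\kappa_{x'}w_{x'})\nabla\kappa_{xx'} .
\]
Therefore
\begin{equation}\label{e.identity}
\E\langle I,\chi\varpi\rangle=2q\,\E\langle I,\chi\alpha\rangle-\E\langle I,\mathsf Ku\rangle .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The left side.}
Let $\kappa_\Gamma$ and $o_\Gamma$ be the maximum and the oscillation of $\kappa$ on a cell $\Gamma$. On $\Gamma$ we have $|\chi-\kappa_\Gamma^2|\le2\kappa_\Gamma o_\Gamma$. By (P3) and \eqref{e.ell},
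\[
\langle I,\chi\varpi\rangle_\Gamma\ge\frac{\beta\kappa_\Gamma^2}{2\Lambda}\|\varpi\|_\Gamma^2-2\kappa_\Gamma o_\Gamma\|I\|_\Gamma\|\varpi\|_\Gamma\ge\frac{\beta\kappa_\Gamma^2}{4\Lambda}\|\varpi\|_\Gamma^2-\frac{4\Lambda}\beta o_\Gamma^2\|I\|_\Gamma^2 .
\]
At distance $\rho$ from $y$, we have $o_\Gamma\le C\diam\Gamma/(\rho\log t)$. Applying (C2) at each dyadic scale gives $\sum_\Gamma o_\Gamma^2|\Gamma|\le C/\log t$. Thus
\begin{equation}\label{e.left}
\langle I,\chi\varpi\rangle\ge\frac\beta{4\Lambda}\mathsf E-\frac C{\beta\log t}\max_{e\subset\mathsf A}I_e^2 .
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The right side.}
Fix $x_0$ in the core and let $\kappa_x>0$. By \eqref{e.res} in the annulus $\{\kappa\ge\kappa_x\}$,
\[
\kappa_x|u_x-u_{x_0}|\le C\sqrt{\log t}\,\|u\|_* .
\]
Since $\sum\mathsf m\kappa\le C\sum\mathsf m\kappa^2$, the same bound holds for $|\bar u-u_{x_0}|$, and so for $\kappa_x|w_x|$. View $\mathsf K$ as an operator from functions on $\{\kappa>0\}$ modulo constants, with the norm $\|\cdot\|_*$, to $1$-forms. Its squared Hilbert--Schmidt norm is at most $C\log t\,\|\nabla\kappa\|^2\le C$. This operator is deterministic. Its singular value decomposition gives deterministic unit $1$-forms $a_j$ supported in $\mathsf A$, and weights $p_j\ge0$ with $\sum_{j\ge1}p_j\le C$, such that $\|\mathsf K^*I\|^2=\sum_{j\ge1}p_j\langle I,a_j\rangle^2$.

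Put $a_0=\chi\alpha/\|\chi\alpha\|$ and $p_0=1$. By \eqref{e.Ebounds},
\begin{equation}\label{e.right}
|2q\langle I,\chi\alpha\rangle|+|\langle I,\mathsf Ku\rangle|\le C\sqrt{\mathsf E}\,\Big(\sum_{j\ge0}p_j\langle I,a_j\rangle^2\Big)^{1/2}.
\end{equation}
Define
\[
T=\frac1\beta\sum_{j\ge0}p_j\langle\tilde J,a_j\rangle^2+\frac1{\beta\log t}\max_{e\subset\mathsf A}\tilde J_e^2 .
\]
Since $\tilde J'$ has the law of $-\tilde J$, equations \eqref{e.identity}--\eqref{e.right} give
\[
\beta\,\E\mathsf E\le C\sqrt{\beta\,\E\mathsf E\;\E T}+C\,\E T .
\]
So $\beta\E\mathsf E\le C\E T$. As $\E\varpi=2\E\omega$, Jensen's inequality gives the stated bound.

\smallskip\noindent\textbf{Step 4.} \emph{Exponential moments.}
We now remove the conditioning. For $x\ge0$ we have $e^{x/\log t}\le e^3(1+t^{-3}e^x)$. Together with convexity, this shows that for $c$ small, $e^{cT_i}$ is at most $C$ times an average of terms $\exp(\langle\tilde J,a\rangle^2/(8\Lambda\beta))$, with $a$ a unit $1$-form supported in $\mathsf A_i$. Forms $a^{(i)}$ from different annuli are orthogonal. With independent standard Gaussians $\mathcal N_i$, (P4) gives
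\[
\E\exp\sum_i\frac{\langle\tilde J,a^{(i)}\rangle^2}{8\Lambda\beta}=\E\exp\frac{\langle\tilde J,\sum_i\mathcal N_ia^{(i)}\rangle}{2\sqrt{\Lambda\beta}}\le\E\exp\sum_i\frac{\mathcal N_i^2}4=2^{m/2}.\qedhere
\]
\end{proof}

\begin{corollary}\label{c.charged}
Disjoint $k$-annuli with outer radii $t_i$ are all clean and of nonzero charge with probability at most $\prod_iCt_i^{-c\beta}$.
\end{corollary}

\begin{proof}
In a clean annulus of charge $q$, the form $\E[\omega\mid\mathcal H]$ has circulation $2\pi q$. By \eqref{e.vortex} and Lemma \ref{l.energy}, the event forces $\E[T_i\mid\mathcal H]\ge c\beta\log t_i$ for all $i$. We conclude by the inequalities of Markov and Jensen.
\end{proof}

\subsection{The induction over scales.}

Recall the islands of Section \ref{ss.sea}, and let $\mathcal W_k$ be the union of those with diameter larger than $L_k$. On $\mathcal E$, let $\cB_k^*$ be the set of points of $\cB_k$ at distance more than $L_k$ from $\mathcal W_k$. Outside $\mathcal E$, let $\cB_k^*=\emptyset$.

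\begin{proposition}\label{pr.sparse}
For $\beta$ large, every $k\ge0$ and every finite set $\mathcal S$ with pairwise distances larger than $10L_k$,
\[
\P(\mathcal S\subset\cB_k^*)\le L_k^{-8b|\mathcal S|}.
\]
\end{proposition}

\begin{proof}
Let $z\in\cB_0^*$. Some side $e$ of $z$ is singular or has $|\eta_e|\ge\pi/2$. If $e$ is in an island, there is a bad block within distance $2L_0$ of $z$. Otherwise $e$ is in the sea, so it is eligible and $|\nabla\theta_e|\le\delta/2$. By Proposition \ref{pr.good} and Lemma \ref{l.split}(3), either alternative occurs at $m$ given points of $\mathcal S$ with probability at most $\exp(-m\beta^c)$. This proves the case $k=0$.

Assume the result for $k$, and write $L=L_k$ and $L'=L_{k+1}$. Set $\rho_j=L^{1+j/Q^2}$. We claim that if $z\in\cB_{k+1}^*$, then $B(z,2L')$ contains one of the following:
\begin{enumerate}
\item[(a)] $Q$ points of $\cB_k^*$ with pairwise distances larger than $10L$;
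\item[(b)] a self-avoiding $*$-path of at least $L^{1/3}$ bad blocks;
\item[(c)] an edge with $|\eta_e|\ge L$;
\item[(d)] a clean $k$-annulus of nonzero charge with radii $2\rho_j$ and $\rho_{j+1}/2$, for some $1\le j<Q^2$.
\end{enumerate}

Suppose that (a), (b) and (c) fail. An island within distance $L'/5$ of $z$ has diameter at most $L'$, since $z\in\cB^*_{k+1}$. As (b) fails and $\ell_2\le L^{0.51}$, its diameter is in fact at most $L$. Hence $\cB_k$ and $\cB_k^*$ agree in $B(z,L'/10)$. As (a) fails, this part of $\cB_k$ is covered by fewer than $Q$ boxes of radius $10L$ centred at points of $\cB_k$. So the group of $z$ has diameter at most $2QD_k$, and it has fewer than $Q$ clusters, each of diameter at most $2Qd_k$. As (c) fails, $|\nu|\le L$ on them. The group was not removed, so one of its clusters $X$ is not neutral.

The centres have fewer than $Q^2/2$ pairwise distances. Choose $1\le j<Q^2$ such that none of these lies in $(\rho_j,\rho_{j+1}]$. Being within distance $\rho_j$ is then an equivalence relation on the centres. Since $\rho_j\le d_k$, the defects covered by one class all lie in one cluster. Therefore some class in $X$ is not neutral. The annulus in (d), drawn around a centre of this class, is clean and has nonzero charge. This proves the claim.

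Now take $m$ points at pairwise distances larger than $10L'$. The probability that a given alternative holds near all of them is at most the $m$-th power of, respectively,
\[
(L'^2L^{-8b})^Q=L'^{-36b},\qquad CL'^2e^{-L^{1/3}},\qquad CL'^2e^{-L^2/4},\qquad CL'^2L^{-c\beta}.
\]
For (a), we used the induction hypothesis and the fact that the $Q$ points may be taken in $B(z,L'/10)$. The other bounds come from Proposition \ref{pr.good}, Lemma \ref{l.split}(3) and Corollary \ref{c.charged}. For $\beta$ large, uniformly in $k$, all four numbers are at most $L'^{-36b}$. Some alternative holds for at least a quarter of the points of $\mathcal S$, so
\[
\P(\mathcal S\subset\cB_{k+1}^*)\le(4L'^{-9b})^{|\mathcal S|}\le L'^{-8b|\mathcal S|}.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{pr.band}}\label{s.power}

We fix $\beta$ large, and let $n$ now denote a large scale. Wolff clusters refer to the reflection $\theta\mapsto\pi-\theta$.

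\subsection{Coarse-grained longitudes are correlated.}

Let $y_1=(20n,0)$ and $y_2=(40n,0)$.

\begin{lemma}\label{l.cross}
For $n$ large, and then $N$ large along the subsequence defining $\mu$,
\[
\P_N\big(B(y_1,3n)\lr B(y_2,3n)\big)\ge\tfrac15 .
\]
\end{lemma}

\begin{proof}
Let $k$ be the largest integer with $L_k\le\sqrt n$, so that $L_k\ge n^{1/(2b)}$. Let $\mathcal C$ be the event that $\cB_k$ does not meet $B(0,n^{3/2})$. By Proposition \ref{pr.sparse} and the Peierls bound on $\mathcal W_k$,
\[
\P(\mathcal E\setminus\mathcal C)\le Cn^3L_k^{-8b}+o(1)=o(1)\qquad(n\to\infty).
\]
Let $S_i$ be the set of vertices of $B(y_i,n)$ that belong to no created cell of $\mathcal P_k$. By (C2), it contains at least half of the box.

If $\cB_k$ meets $B(y_i,2n)$, set $F_i=0$. Otherwise, write $\omega^0=\nabla\phi$ on $B(y_i,n)$ with $\phi\equiv\theta$ mod $2\pi$. Let $\Phi_i$ be the average of $\phi$ over $S_i$, and set $F_i=e^{\mathrm i\Phi_i}$. This does not depend on the choice of $\phi$. By (C3), $F_i$ depends only on the decorated configuration in $B(y_i,3n)$. It transforms like $e^{\mathrm i\theta}$ under rotations and vertical reflections of the spins.

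On $\mathcal C$, we can use the same function $\phi$ for both boxes. Passing from $\omega^0$ to $\omega$ does not change it on $S_1\cup S_2$. By the Poincar\'e inequality in the rectangle $[19n,41n]\times[-n,n]$, we have
\[
\Phi_1-\Phi_2=\langle\omega,a\rangle,
\]
where $a$ is a $\mathcal G_k$-measurable $1$-form supported in this rectangle, with $\|a\|\le C$. The rectangle lies in the core of the $k$-annulus $\{\sqrt n\le|x|\le n^{3/2}\}$. Take $\mathcal H$ and $T$ from Lemma \ref{l.energy} for this annulus. Given $\mathcal H$, the squared mean of $\langle\omega,a\rangle$ is at most $C\beta^{-1}\E[T\mid\mathcal H]$. Its variance is at most $C/\beta$, by (P2), \eqref{e.ell} and Brascamp--Lieb. Hence
\[
\E\big[(\Phi_1-\Phi_2)^2\1_{\mathcal C}\big]\le C/\beta .
\]

Outside $\mathcal E$, all edges of the sea are singular. Their plaquettes lie in an infinite group, which is never removed. The sea meets $B(y_1,n)$ with probability $1-o(1)$, so $\P(F_1\ne0,\mathcal E^c)=o(1)$. Altogether,
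\[
\mathrm{Re}\,\E[F_1\overline{F_2}]\ge\P(\mathcal E)-C/\beta-o(1)\ge0.45 .
\]
Rotation invariance gives $\E[F_1F_2]=0$. Therefore the local odd functions $f_i=\E[\mathrm{Re}\,F_i\mid\sigma]$ satisfy $\mu(f_1f_2)\ge0.22$. We conclude by \eqref{e.wolff2}.
\end{proof}

\subsection{From one crossing to a pointwise bound.}

Let $R=2\lceil n^{C_0\beta}\rceil$, with $C_0$ a large constant. Along an open path as in Lemma \ref{l.cross}, both coordinates $x^+$ and $x^-$ vary by at least $8n$. Stop the path as soon as both have range at least $n$, or one has range $R$.

Suppose first that one range reaches $R$ while the other is smaller than $n$. Then the starting point $u$ is joined to a point $u'$ of a diagonal line $x^\pm=u^\pm+R/2$ or $x^\pm=u^\pm-R/2$, by an open path that stays on one side of this line. There are at most $Cn^3$ choices for the line and for $(u,u')$. Let $\bar u$ be the mirror image of $u$. By reflection positivity and Lemma \ref{l.wolff}, each choice has probability at most $\P_N(u\lr\bar u)^{1/2}\le CR^{-c/\beta}$. For $C_0$ large, this case has probability at most $\frac1{10}$.

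So, with probability at least $\frac1{10}$, the bounding rectangle of the stopped path in the coordinates $(x^+,x^-)$ has both sides in $[n,R]$. By the pigeonhole principle, there are a deterministic such rectangle, and a marked point on each of its sides, such that the four points are connected inside the rectangle with probability at least $R^{-C}$. Reflect this event twice in each direction. With probability at least $R^{-16C}$, all marked points of the resulting $4\times4$ array of rectangles lie in one cluster.

This cluster contains a path $\pi_1$ crossing the array within its second row, and a path $\pi_2$ crossing it within its second column. If $2|x|<n$, then by planarity $\pi_1+x$ and $\pi_2$ share a vertex $u$. For this vertex, $u\lr u-x$. Summing over $u$ and using translation invariance gives $\P_N(0\lr x)\ge R^{-C}$.

Given $x\ne0$, take $n=\max(n_0,2|x|+1)$, with $n_0$ large enough for the above. By Lemma \ref{l.wolff}, there is $c'>0$, independent of $x$, such that
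\[
G(x):=\mu\big(\cos(\theta_0-\theta_x)\big)\ge c'\,|x|^{-C\beta}.
\]

\subsection{Conclusion.}

The law of one spin has a bounded density, so $\mu_N(|\sigma_0^{1,2}|\le t)\le C_\beta t^2$. By Lemma \ref{l.wolff}, the mean of $\cos(\theta_0-\theta_x)$ given the latitudes lies in $[0,|x|^{-c/\beta}]$. Hence, for every $t>0$,
\[
t^2\big(G(x)-2C_\beta t^2\big)\le\mu\big(\sigma_0^{1,2}\cdot\sigma_x^{1,2}\big)\le|x|^{-c/\beta}.
\]
The choice $t^2=G(x)/(4C_\beta)$ gives \eqref{e.BKT}. This proves Proposition \ref{pr.band}, and with it Theorem \ref{th.main}. \qed

\section{Open Problems}

\begin{OP}
Our results concern periodic states, and our exponent $\alpha_1=O(\beta)$ is far from the expected order $1/\beta$. Can one find the correct exponent, and treat free boundary conditions?
\end{OP}

\begin{OP}
Can the a priori measure be tuned, as a function of $g$ and $\beta$, so as to cancel the potential found in Theorem \ref{th.select} and restore exponential decay without order? This would be the form in which the Ricci flow prediction can still hold on the lattice.
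\end{OP}

\end{document}
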